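\documentclass[reqno,11pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand\cc{\mathbf c}
\newcommand\Z{\mathbb Z}
\newcommand\E{\mathbb E}
\newcommand\Pp{\mathbb P}
\newcommand\D{\mathbb D}
\newcommand\cD{\mathcal D}
\newcommand\cP{\mathcal P}
\newcommand\cG{\mathcal G}
\newcommand\hm{\operatorname{hm}}
\newcommand\one{\mathbf 1}
\newcommand\eps{\varepsilon}

\title[Six-vertex model with bounded boundary conditions]{Conformal invariance of the six-vertex height function with arbitrary bounded boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the six-vertex model with weights $\mathbf a=\mathbf b=1$ and $1\le\cc\le2$ in finitely connected domains, with no regularity assumed on the boundary. We prove that for \emph{every} uniformly bounded sequence of boundary conditions, the centred height function converges to the Gaussian free field with zero boundary values. This was known for piecewise constant boundary conditions in simply connected domains.

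The main step is a mixing estimate up to the boundary. It rests on the real stability of the partition function, which yields a triangle inequality, and on an interpolation of boundary conditions in steps of height one.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}

In its disordered phase, the six-vertex model is predicted to look like a Gaussian free field (GFF) at large scales. For domino tilings, which correspond to the free-fermion point, this goes back to Kenyon \cite{Ken00,Ken01}. Much more has recently been proved for the weights $\mathbf a=\mathbf b=1$. In the full plane, convergence was obtained by Duminil-Copin, Kozlowski, Lammers and Manolescu \cite{DKLM} for $\sqrt3\le\cc\le2$, and by OpenAI \cite{OA1} for $0<\cc\le2$. Averous, Duminil-Copin, He, Lammers and Manolescu \cite{ADHLM} showed that, for $\cc\ge1$, convergence in the plane implies convergence in simply connected domains whose boundary consists of finitely many flat arcs, with unit jumps between them. Constant boundary conditions in Jordan domains are also treated in \cite{OA2}, for $1<\cc\le2$.

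These finite-volume results use the symmetry of the model about the height of a flat boundary. That symmetry is lost for a general boundary condition, even one with values in $\{0,1\}$. Correlations are still harmonic in the bulk \cite{ADHLM}. However, the layer along the boundary might have several phases with long-range order, and the limit would then be a GFF plus a \emph{random} harmonic function. Excluding this is the problem of boundary mixing. It is left open in \cite[Section~1.5.1]{ADHLM}, where it is identified as the obstacle to a convergence theorem for the centred height function.

We solve this problem for all bounded boundary conditions and all $1\le\cc\le2$.

\subsection{Definition of the six-vertex model on discrete domains}

Colour the faces of $\Z^2$ even and odd, as on a chessboard. Two faces are \emph{adjacent} if they share a side, and \emph{$*$-adjacent} if they share a vertex. ``Connected'' refers to the first notion. Distances are taken in the supremum norm, and $\Lambda_r(x)$ is the box of radius $r$ around $x$.

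\medskip\noindent\textbf{Domains.}
Let $\Omega$ be a finite set of faces, and let $\widehat\Omega$ be the open $\frac14$-neighbourhood of their union. The edges of the lattice cut $\widehat\Omega$ into the faces of $\Omega$ and thin pieces along the boundary, called \emph{cells}. Each cell lies in a face outside $\Omega$ and inherits its parity. Faces of $\Omega$ and cells are called \emph{sites}, and two sites are adjacent if they share a piece of an edge. Four sites meet at each vertex of a face of $\Omega$. A cell adjacent to no face of $\Omega$ is a \emph{corner}.

We call $\Omega$ \emph{simply connected} if it is $*$-connected and its complement is connected. Then $\widehat\Omega$ is a Jordan domain and the cells are cyclically ordered. We write $d(x)$ for the distance from $x$ to the complement of $\Omega$, and $\hm_\Omega$ for harmonic measure in $\widehat\Omega$.

\medskip\noindent\textbf{Height functions.}
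A \emph{height function} is a real function $h$ on sites which changes by at most $1$ between adjacent sites and which, on each site other than a corner, is an integer of the parity of that site. For $k\in\Z$, let $\pi_k$ be the height function with values in $\{k,k+1\}$ that has the parity of the site everywhere. A \emph{boundary condition} $\zeta$ is the restriction of a height function to the cells. The measure $\Pp^\zeta_\Omega$ gives each height function extending $\zeta$ a probability proportional to
\begin{equation}\label{eq:weight}
w(h)=\prod_{\{x,y\}}\cc^{-|h(x)-h(y)|/2},
\end{equation}
where the product is over pairs of sites that are diagonally opposite at a vertex. Set $u^\zeta_\Omega(x)=\E^\zeta_\Omega[h(x)]$.

Orient each edge so that the higher site is on its left. Then \eqref{eq:weight} is, up to a constant, the six-vertex weight with $\mathbf a=\mathbf b=1$. Real values at corners allow us to treat the usual conventions together. If a corner carries an integer of its own parity, its vertex has the usual weight. If it carries the average of its two neighbours, its vertex has constant weight, as in \cite{ADHLM}.

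\medskip\noindent\textbf{Convergence of domains.}
Let $\cD\subset\mathbb C$ be a domain and let $\Omega_\delta$ be finite $*$-connected sets of faces of $\delta\Z^2$. We write $\Omega_\delta\to\cD$ if:
\begin{enumerate}
\item every compact subset of $\cD$ is covered by $\Omega_\delta$ for small $\delta$, and every point of $\partial\cD$ is a limit of faces outside $\Omega_\delta$;
\item for some fixed $m$ and $\rho>0$, the complement of $\Omega_\delta$ has at most $m$ components, which have diameters and mutual distances at least $\rho$ and which all meet the disc of radius $1/\rho$ around $0$.
\end{enumerate}
For simply connected domains this is Carath\'eodory convergence.

\subsection{Basics on the Gaussian free field}

Let $G_\cD$ be the Dirichlet Green function of $\cD$, normalised by $G_\cD(x,y)=-\frac1{2\pi}\log|x-y|+O(1)$ near the diagonal. Condition (2) makes every point of $\partial\cD$ regular. The GFF $\Gamma^\cD$ is the centred Gaussian distribution with covariance $G_\cD$, and its law is conformally invariant. We set
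\[
\sigma^2=\frac1{\arcsin(\cc/2)}=\frac2{\arccos\Delta},\qquad \Delta=1-\frac{\cc^2}2 .
\]

\subsection{Main results of the paper}

Throughout, $\cc\in[1,2]$ is fixed, and constants may depend on it.

\begin{theorem}[Scaling limit with bounded boundary conditions]\label{thm:main}
Let $\Omega_\delta\to\cD$, and let $\zeta_\delta$ be any boundary conditions with $\sup_\delta\max|\zeta_\delta|<\infty$. Let $h_\delta$ have law $\Pp^{\zeta_\delta}_{\Omega_\delta}$ and mean $u_\delta$. Then $h_\delta-u_\delta$ converges to $\sigma\Gamma^\cD$. More precisely, for every $n$,
\[
\E\Big[\prod_{i=1}^n\big(h_\delta(x_i)-u_\delta(x_i)\big)\Big]\longrightarrow\sum_{\text{pairings}}\ \prod_{\{i,j\}}\sigma^2G_\cD(x_i,x_j)
\]
locally uniformly on $n$-tuples of distinct points of $\cD$, and the integrals of $h_\delta-u_\delta$ against continuous compactly supported functions converge jointly in law. Moreover, every subsequence of $(u_\delta)$ has a further subsequence converging locally uniformly to a harmonic function.
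\end{theorem}

Centring is needed, since nothing is assumed on the convergence of $\zeta_\delta$. The next result is the core of the paper. It says that the mean near a boundary arc is determined by the data on that arc.

\begin{theorem}[Boundary mixing]\label{thm:mixing}
For all integers $K,N\ge1$ and all $\eps>0$, there exists $L$ such that the following holds. Let $U$ be simply connected, let $A$ be a union of at most $N$ arcs of cells of $U$, and let $x\in U$ be at distance at least $L$ from the complement of $U$. Let $\Omega,\Omega'\supset U$ carry boundary conditions $\zeta,\zeta'$ bounded by $K$. Assume that every cell of $U$ outside $A$ lies in a cell of $\Omega$ and in a cell of $\Omega'$, on which $\zeta$ and $\zeta'$ agree. Then
\[
\big|u^\zeta_\Omega(x)-u^{\zeta'}_{\Omega'}(x)\big|\le(2K+2)\hm_U(x,A)+\eps .
\]
\end{theorem}

The mean can therefore be computed whenever the boundary condition has a local symmetry.

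\begin{corollary}[Explicit boundary values]\label{cor:explicit}
In Theorem~\ref{thm:main}, let $\Omega_\delta$ be simply connected, with conformal maps $\varphi_\delta:\widehat\Omega_\delta\to\D$ converging to a conformal map $\varphi:\cD\to\D$. Let $b$ be a function on $\partial\D$. Assume that almost every $p\in\partial\D$ has a neighbourhood such that, for small $\delta$, the cells mapped into it either all have height $b(p)$, or form a horizontal or vertical segment with heights alternating between $b(p)\pm\frac12$. Then $h_\delta$ converges to $\sigma\Gamma^\cD+H_b\circ\varphi$, where $H_b$ is the harmonic extension of $b$.
\end{corollary}

This covers the boundary conditions of \cite{ADHLM}. It also allows jumps of any size, infinitely many jumps, and arbitrary bounded behaviour near the jumps.

\subsection{Discussion}

\subsubsection{What is used}
We take as inputs the bulk estimates of \cite{ADHLM} and its convergence theorem for constant boundary conditions. They are stated in Section~\ref{sec:inputs}. Their hypothesis, convergence in the plane, holds for every $\cc\in[1,2]$ by \cite[Theorem~1.1]{OA1}. The range of $\cc$ is thus due to these two preprints. Our contribution concerns the boundary.

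\subsubsection{What remains open}
The complete statement would cover all weights with $-1\le\Delta<1$. We do not reach $\cc<1$, where monotonicity fails, nor $\mathbf a\ne\mathbf b$, where we lack the bulk inputs. Some restriction on the size of $\zeta_\delta$ is necessary, since boundary conditions of maximal slope freeze the model. We do not compute the limiting mean for boundary patterns without a symmetry.

\section{Proof overview}

Raise the boundary condition by $2$ on an arc $A$, and call the resulting change of the mean the \emph{influence} of $A$. In the limit it is a harmonic function with values in $[0,2]$. We must show that it equals twice the harmonic measure of $A$.

\subsection{Positive influence implies full influence}
Cut the boundary into four arcs $A_1,\dots,A_4$. A cross-ratio $q\in(0,1]$ of partition functions measures the interaction of $A_1$ with $A_3$, and a second one, $q'$, that of $A_2$ with $A_4$. The value $1$ means no interaction. We prove two inequalities.

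The first is $\sqrt q+\sqrt{q'}\ge1$. It holds because the vertex weights form a real stable polynomial when $\cc\le2$. Stable vertex polynomials have been used to count Eulerian orientations \cite{BC}, and square-root exchange inequalities for stable polynomials appear in \cite{ALOVV}. At the free-fermion point, the corresponding relation is Kuo's condensation identity \cite{Kuo}.

The second says that two arcs which both influence the same box must interact. It comes from exchanging heights between two independent samples, in the spirit of Sheffield's cluster swapping \cite{She}. We use the coefficientwise form of the four functions theorem \cite{AD,Chr,CP}.

Suppose that every arc has at least \emph{half} of its expected influence. If $A_3$ is short, then $A_2$ and $A_4$ interact at many scales, so $q'$ is small. Hence $q$ is close to $1$, and $A_1$ has no influence near $A_3$. This forces every arc to have exactly its expected influence.

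\subsection{Half steps}
Lowering a boundary condition by at most $2$ lowers the mean by at most $2$, which is too crude to supply the hypothesis above. But the model is also invariant under $h\mapsto h(\cdot-e)+1$, for a unit vector $e$. Using this symmetry, we join any bounded boundary condition to a flat one by a bounded number of steps, each of which changes the mean by at most $1$. Full influence at one step gives half influence at the next, and hence full influence again.

\subsection{Organisation}
Sections~\ref{sec:basics} and~\ref{sec:rsw} collect monotonicity properties and a priori estimates. Section~\ref{sec:ineq} proves the two inequalities. Theorem~\ref{thm:mixing} is proved in Section~\ref{sec:mixing}. Section~\ref{sec:gff} deduces Theorem~\ref{thm:main} by solving a boundary value problem for the correlations, as in \cite{Ken00,ADHLM}.

\section{Basic properties and known results}\label{sec:basics}

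We work in lattice units until Section~\ref{sec:gff}. The bound $K\ge1$ is an integer. The model is invariant under $h\mapsto-h$ and under adding an integer to $h$. An odd integer exchanges the two parities, which is harmless.

\subsection{Monotonicity}

Conditioning on the heights of some faces gives the model on the remaining faces, with the induced boundary condition. Since $\cc\ge1$,
\begin{equation}\label{eq:lattice}
w(h\vee h')\,w(h\wedge h')\ge w(h)\,w(h').
\end{equation}
By Holley's inequality, $\Pp^\zeta_\Omega$ is stochastically increasing in $\zeta$. Moreover,
\begin{equation}\label{eq:coupling}
\text{if $|\zeta-\zeta'|\le2j$ with $j\in\mathbb N$, the two measures can be coupled so that $|h-h'|\le2j$.}
\end{equation}
To see this, run the two heat-bath dynamics from the maximal height functions, with the same randomness. The updates are monotone and commute with adding $2$.

The next lemma is essentially known \cite{DKMO,LO}. We include the proof because of our convention at corners.

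\begin{lemma}[Absolute value]\label{lem:abs}
If $\zeta\ge0$, then $|h|$ is positively associated, and $\E[h(x)\mid |h|]$ is a nonnegative increasing function of $|h|$.
\end{lemma}

\begin{proof}
Write $h=sH$ with $H=|h|$ and signs $s$, equal to $+$ on the cells. The factor of $\{x,y\}$ in \eqref{eq:weight} is
\[
\cc^{-\max(H_x,H_y)/2}\,\cc^{\,s_xs_y\min(H_x,H_y)/2}.
\]
Two adjacent sites must have the same sign exactly when the even one has $H\ge2$. Given $H$, the signs therefore form a ferromagnetic Ising model whose couplings, some of them infinite, increase with $H$. Griffiths' inequalities give the second claim.

They also show that the Ising partition function is log-supermodular in the couplings and increasing in the finite ones. The couplings of $H\wedge H'$ are the minima of those of $H$ and $H'$. Those of $H\vee H'$ are at least the maxima, with equality for the couplings between adjacent sites. The factors $\cc^{-\max(H_x,H_y)/2}$ are log-supermodular, and the factor $\frac12$ for each face with $H=0$ is a single-site weight. So the law of $H$ satisfies the FKG lattice condition.
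\end{proof}

In particular, we have the \emph{maximum principle}: $|\zeta|\le K$ implies $|u^\zeta_\Omega|\le K$.

\begin{lemma}[Restricting the domain]\label{lem:push}
Let $U\subset\Omega$ and $|\zeta|\le K$. There are boundary conditions $\zeta^\pm$ on $U$, bounded by $K+1$ and equal to $\zeta$ inside the cells of $\Omega$, such that $u^{\zeta^-}_U\le u^\zeta_\Omega\le u^{\zeta^+}_U$ on $U$.
\end{lemma}

\begin{proof}
By symmetry we only construct $\zeta^-$. Add $K$, so that $\zeta\ge0$, and let $\underline h$ be the smallest extension of $\zeta$. The smallest possible value of $|h|$ is $\underline h\vee\pi_0$. The event that $|h|$ takes this value on $\Omega\setminus U$ is decreasing in $|h|$. By Lemma~\ref{lem:abs}, conditioning on it lowers the mean. On this event, $h\ge\underline h\vee\pi_{-1}$ on $\Omega\setminus U$. Take for $\zeta^-$ the boundary condition induced by $\underline h\vee\pi_{-1}$.
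\end{proof}

\subsection{The percolation representation and the bulk inputs}\label{sec:inputs}

Join diagonally neighbouring even faces by edges. Given $h$, declare such an edge \emph{open} with probability $0$ if its endpoints have different heights. Otherwise declare it open with probability $1$ if the two odd faces across it have different heights, and with probability $1/\cc$ if they have the same height. These choices are independent. Let $\omega^+$ and $\omega^-$ be the open edges with height in $4\Z$ and in $4\Z+2$. This representation is due to \cite{Lis,GL}. An \emph{even domain} is the set of faces inside a circuit of such edges. Let $\mu$ be the full-plane measure on gradients, and let $\Delta_rh(x)$ be $h(x)$ minus the average of $h$ over the circle of radius $r$ around $x$.

\begin{theorem}[\cite{ADHLM}, with the full-plane input of \cite{DKLM,OA1}]\label{thm:inputs}
\leavevmode
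\begin{enumerate}
\item[(a)] An open edge carries no interaction between the two odd faces across it. Given an open circuit and everything outside it, the law inside is the one with constant boundary condition.
\item[(b)] There are $p>0$ and $r_0$ with the following property. Take an even domain containing $\Lambda_{4r}$, $r\ge r_0$, with constant boundary condition. Condition on the heights modulo $4$ of some even faces and on the states of some edges. If all conditions within $\Lambda_{4r}\setminus\Lambda_r$ have the form ``$h\in4\Z$'' or ``this edge is in $\omega^+$'', then $\omega^+$ contains a circuit in $\Lambda_{3r}\setminus\Lambda_{2r}$ around $\Lambda_{2r}$ with probability at least $p$. The same holds for $\omega^-$.
\item[(c)] Let $\gamma_1\subset\Lambda_{10r}\setminus\Lambda_{5r}$ and $\gamma_2\subset\Lambda_{40r}\setminus\Lambda_{20r}$ be circuits of adjacent faces around the origin. Let $E_i$ prescribe the gradient on $\gamma_i$, with oscillation at most $t$. For large $r$, $\mu[E_1\cap E_2]\le C(t)\mu[E_1]\mu[E_2]$.
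\item[(d)] As $r\to\infty$, $\mu[\Delta_rh(x)\mid\text{the gradient outside }\Lambda_{4r}(x)]\to0$ in probability.
\item[(e)] For even domains $\Omega_\delta\to\cD$ with zero boundary condition, $\E[h_\delta(x)h_\delta(y)]\to\sigma^2G_\cD(x,y)$ locally uniformly off the diagonal.
\end{enumerate}
\end{theorem}

Items (a) and (b) combine the Markov, FKG and RSW statements of \cite[Sections~3.2--3.3]{ADHLM}. Item (c) is the quasi-independence lemma of Section~4.2 there. Item (d) is stated in Section~2.3 and proved in Section~8.1, and item (e) is a special case of the convergence theorem in Section~1.4.3.

\section{Consequences of the RSW theory}\label{sec:rsw}

\subsection{Moment bounds}

Let $\mathrm{Cr}(x,r,t)$ be the event that a $*$-path of faces of $\Omega$ with $|h|>t$ joins $\Lambda_r(x)$ to the outside of $\Lambda_{2r}(x)$. The \emph{$t$-exploration at scale $r$} first reveals all faces outside $\Lambda_{2r}(x)$. It then repeatedly reveals the $*$-neighbours of revealed faces with $|h|>t$. It stops, and \emph{fails}, if it finds such a face in $\Lambda_r(x)$. It never enters $\Lambda_{r-1}(x)$, and failure implies $\mathrm{Cr}(x,r,t)$. If it succeeds and $|\zeta|\le t$, the unrevealed faces have a boundary condition bounded by $t$.

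Let $d_\infty(x)$ be the distance from $x$ to the unbounded component of the complement of $\Omega$, and set $\ell(x,r)=K+\log(2+d_\infty(x)/r)$.

\begin{lemma}[A priori bounds]\label{lem:apriori}
If $|\zeta|\le K$, then for $x\in\Omega$, $r\ge1$, $t\ge0$ and $p\geq1$,
\begin{gather}
\Pp[\mathrm{Cr}(x,r,C\ell(x,r)+t)]\le Ce^{-t/C},\label{eq:tail}\\
\big\|\E[h(x)\mid h\text{ outside }\Lambda_r(x)]\big\|_p\le C_p\,\ell(x,r).\label{eq:cond}
\end{gather}
If $r_i-1$ is the distance from $x_i$ to the nearest other point among $x_1,\dots,x_n$, then
\begin{equation}\label{eq:corr}
\big|\E[h(x_1)\cdots h(x_n)]\big|\le C_n\prod_i\ell(x_i,r_i).
\end{equation}
\end{lemma}

\begin{proof}
We begin with \eqref{eq:tail}. As $h$ is Lipschitz, we may assume $r\ge4r_0$.

Suppose first that the complement of $\Omega$ is connected. Let $\Omega^\circ$ be obtained by removing the even faces adjacent to an odd face outside $\Omega$. By \eqref{eq:coupling}, applied given the heights of the removed faces, it suffices to treat the zero boundary condition on $\Omega^\circ$. This is the law in a large even domain, conditioned on all edges around odd faces outside $\Omega$ being open.

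Let $S_0$ be the open planar region left when the closed squares bounded by these edges are removed. Let $S_{j+1}$ be the union of the interiors of the circuits in $S_j$ of $\omega^-$ (for even $j$) or of $\omega^+$ (for odd $j$). The outer boundary of a $*$-cluster of odd faces with $h\ge3$ is a circuit of $\omega^-$. By symmetry and induction, $|h|\le2j$ outside $S_j$. Hence a $*$-path with $|h|>2j+1$ stays in one component of $S_j$.

Let $\rho_j$ be the distance from $x$ to the complement of $S_j$, attained at $z$. This complement is connected and unbounded. Apply Theorem~\ref{thm:inputs}(b) given $S_j$, with all edges outside $S_j$ counted as open. If $\rho_j>r$, use the annulus around $z$ with radii $\rho_j/2$ and $3\rho_j/4$. The circuit meets the complement of $S_j$, so it avoids $S_{j+1}$, and $\rho_{j+1}\le\rho_j/2$. If $\rho_j\le r$, use the annulus around $x$ with radii $r$ and $3r/2$. Then no component of $S_{j+1}$ joins $\Lambda_r(x)$ to the outside of $\Lambda_{2r}(x)$. Each attempt succeeds with conditional probability at least $p$, and $O(\log(2+d(x)/r))$ successes suffice. This gives \eqref{eq:tail}.

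If $\Omega$ has holes, fill them, use the boundary condition $\pi_0$, and condition on $|h|=\pi_0$ in the holes. By Lemma~\ref{lem:abs}, this conditioning decreases the probability of $\mathrm{Cr}$. It produces a mixture of boundary conditions on $\Omega$ bounded by $1$, and \eqref{eq:coupling} concludes.

For \eqref{eq:cond}, run the $t_j$-exploration at scale $s_j=4^{-j}r/2$ for $j=0,1,\dots$, with $t_j=C\ell(x,s_j)+j$, until the first success $\tau$. When $s_j<2$, reveal everything and declare success if $|h(x)|\le t_j$. By \eqref{eq:tail}, $\tau$ has an exponential tail. By the maximum principle, the conditional mean of $h(x)$ at time $\tau$ is bounded by $t_\tau\le C(\ell(x,r)+\tau)$. This proves \eqref{eq:cond}, and also $\|h(x)\|_p\le C_p\ell(x,1)$.

Finally, in \eqref{eq:corr}, replace each $h(x_i)$ with $r_i\ge10$ by its conditional mean given the outside of $\Lambda_{r_i/4}(x_i)$, and use H\"older's inequality.
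\end{proof}

\subsection{Harmonicity}

We need the harmonicity theorem of \cite{ADHLM} for our wider class of boundary conditions.

\begin{lemma}[Conditional harmonicity]\label{lem:harm}
Fix $K,\lambda,p$. As $r\to\infty$,
\[
Y:=\E[\Delta_rh(x)\mid h\text{ outside }\Lambda_{4r}(x)]\longrightarrow0\quad\text{in }L^p,
\]
uniformly over $\Omega\supset\Lambda_{50r}(x)$ with $d_\infty(x)\le\lambda r$ and over $|\zeta|\le K$.
\end{lemma}

\begin{proof}
By \eqref{eq:cond}, it suffices to prove convergence in probability. The variable $Y$ is a function of the gradient along the boundary of $\Lambda_{4r}(x)$, the same function as under $\mu$. Let $\Phi=\E[h(x)\mid h\text{ outside }\Lambda_{4r}(x)]$, so that $h-\Phi$ is also a function of the gradient.

By Lemma~\ref{lem:apriori}, for large $t$ the following holds with probability close to $1$: $|\Phi|\le t$, and both annuli of Theorem~\ref{thm:inputs}(c), centred at $x$, contain a circuit with $|h|\le t$. Let $\gamma_2$ be the outermost such circuit in the outer annulus. Let $\gamma_1$ be the innermost circuit with $|h-\Phi|\le2t$ in the inner annulus.

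Given $\gamma_2$ and its exterior, the gradient inside has law $\mu$ conditioned on the gradient on $\gamma_2$. The event that $\gamma_1$ exists and $|Y|>\eps$ is a disjoint union of events prescribing the gradient on and inside $\gamma_1$. By (c) and the Markov property, its conditional probability is at most $C(4t)\mu[|Y|>\eps]$. This tends to $0$ by (d).
\end{proof}

Averaging over the radius shows that, at macroscopic scale, the mean is within $o(1)$ of its convolution with a smooth radial kernel. Hence, for bounded boundary conditions, \emph{the means are precompact for locally uniform convergence, and their limits are harmonic}.

\subsection{A local maximum principle}

Let $\Omega(x,R)$ be the $*$-component of $x$ in $\Omega\cap\Lambda_R(x)$.

\begin{lemma}[Local maximum principle]\label{lem:localmax}
For every $K$ and $\eps>0$ there exists $L$ such that the following holds. Let $\Omega$ have connected complement, $|\zeta|\le K$ and $k\in\Z$. If $\zeta\le k$ on all cells touching $\Omega(x,Ld(x))$, then $u^\zeta_\Omega(x)\le k+\eps$.
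\end{lemma}

\begin{proof}
We may take $k=0$, after doubling $K$. Write $d=d(x)$. For $j\ge1$, let $\theta_j(R)$ be the supremum of $u^\xi_U(x)\vee0$ over the following triples $(U,O,\xi)$:
\begin{itemize}
\item the complement of $U$ is connected and at distance $d$ from $x$;
\item $O$ is a connected set of faces with finite complement, disjoint from $U\cup\Lambda_R(x)$;
\item $\xi\le j$ on the cells lying in $O$, and $\xi\le0$ on the other cells.
\end{itemize}
By monotonicity we may assume $\xi\ge-1$.

A successful $t$-exploration at scale $Ld/2$ produces such a triple with $j=t$. Here $U$ is the unrevealed $*$-component of $x$, and $O$ consists of the outside of $\Lambda_{Ld}(x)$ and the $3\times3$ blocks around the revealed faces with $|h|>t$. Failure contributes at most $C(K)e^{-t/C}$ to the mean, by Lemma~\ref{lem:apriori} and the Cauchy--Schwarz inequality. It therefore suffices to prove that, for each $j$, $\theta_j(R)\to0$ as $R/d\to\infty$.

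Fix a triple. If $j\ge2$, add $2-j$ to the heights. In all cases $\xi\le2$ in $O$ and $\xi\le0$ elsewhere. We build a dominating measure $\nu$, starting from a large even domain with boundary height $2$. Among the even faces adjacent to an odd face outside $U$, those adjacent to an odd face of $O$ are conditioned to have height in $4\Z+2$, and the others to have height in $4\Z$. Every edge around an odd face outside $U$ whose endpoints are of the same kind is conditioned to be open.

The faces of the first kind have height $2$. Each open cluster of prescribed edges of the second kind is diagonally adjacent to one of them, so it has height $0$ or $4$. Thus $\nu$ is a mixture of boundary conditions on $U^\circ$, each dominating any boundary condition that $\Pp^\xi_U$ can induce there. One of these clusters joins $\Lambda_{d+2}(x)$ to the outside of $\Lambda_{R/2}(x)$, and we further condition it to have height $0$. By the symmetry $h\mapsto4-h$, this does not change the law of $\omega^+$.

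By Theorem~\ref{thm:inputs}(b), there is $\alpha>0$ such that, with $\nu$-probability at least $1-C(d/R)^\alpha$, the annulus $\Lambda_{R/2}(x)\setminus\Lambda_{\sqrt{Rd}}(x)$ contains a circuit of $\omega^+$ around $x$. Such a circuit has height $0$.

If $j=1$, the conditional mean of $h(x)$ given the outermost such circuit is $0$ by symmetry. With \eqref{eq:cond}, we get $\theta_1(R)\le C(d/R)^{\alpha/2}$.

If $j\ge2$, the circuit prevents $*$-paths with $h\ge2$ from crossing the annulus. By domination, such a crossing has probability at most $C(d/R)^\alpha$ under $\Pp^\xi_U$. Explore the $*$-cluster of $\{h\ge2\}$ from the outside of $\Lambda_{R/2}(x)$. If it does not cross, we obtain a triple with $j-1$ in place of $j$. Hence
\[
\theta_j(R)\le\theta_{j-1}(\sqrt{Rd}-1)+C_j(d/R)^{\alpha/2},
\]
and the claim follows by induction.
\end{proof}

\section{Two inequalities between partition functions}\label{sec:ineq}

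In this section $\Omega$ is simply connected. A \emph{decorated boundary condition} $\cP$ is a boundary condition together with prescribed heights on some faces of $\Omega$, each \emph{attached} to an adjacent cell. The other faces are \emph{free}. The free set has connected complement, so Section~\ref{sec:rsw} applies to it. Let $Z(\cP)$ be the sum of the weights \eqref{eq:weight}, and call $\cP$ \emph{admissible} if $Z(\cP)>0$.

Group each corner with the cell that follows it counterclockwise. From now on, arcs are unions of groups, and the vertices at which they end are called \emph{junctions}. Let $\cP^A$ be obtained by adding $2$ on the arc $A$ and on the faces attached to it. This may leave a corner at distance more than $1$ from a neighbour. We allow this when its two neighbours differ by $2$. The opposite face is then frozen, so the value at the corner only contributes a constant factor to the weight. Inequality \eqref{eq:lattice} remains valid.

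For disjoint arcs $A$ and $B$, set
\[
q(\cP;A,B)=\frac{Z(\cP^A)\,Z(\cP^B)}{Z(\cP)\,Z(\cP^{A\cup B})}.
\]

\subsection{The triangle inequality}

\begin{proposition}\label{prop:triangle}
Let $A_1,\dots,A_4$ be consecutive arcs partitioning the cells. If all decorated boundary conditions involved are admissible, then
\[
\sqrt{q(\cP;A_1,A_3)}+\sqrt{q(\cP^{A_1\cup A_3};A_2,A_4)}\ge1 .
\]
\end{proposition}

\begin{proof}
A real polynomial is \emph{stable} if it has no zero with all variables in the open upper half-plane. We use two facts from \cite{COSW}. First, stability is preserved by products, by setting a variable to $0$, and by derivatives in directions with nonnegative coordinates, unless the result vanishes identically. Second, a quadratic form with nonnegative coefficients is stable if and only if its matrix has exactly one positive eigenvalue.

For each side $f$ of a face of $\Omega$ and each endpoint $v$ of $f$, let the variable $z_{v,f}$ mark that $f$ points towards $v$. At each of the four junctions, the increment of the boundary condition takes two values, which differ by $2$. At the $i$-th junction, let $y_i$ mark the value for which fewer sides point towards the junction. Let $P_v$ be the generating polynomial of the weights at $v$. We check that each $P_v$ is stable.

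If four sides meet at $v$, then $P_v$ is proportional to
\begin{equation}\label{eq:vertex}
z_1z_2+z_2z_3+z_3z_4+z_4z_1+\cc(z_1z_3+z_2z_4).
\end{equation}
The eigenvalues of this form are proportional to $\cc+2$, $\cc-2$, $-\cc$ and $-\cc$. It is stable because $\cc\le2$.

If three sides meet at $v$, the fourth arrow is prescribed. Then $P_v$ is obtained from \eqref{eq:vertex} by differentiating in $z_4$ or setting $z_4=0$. At a junction it is \eqref{eq:vertex} with $z_4=y_i$.

If two sides meet at $v$, then $P_v$ is a monomial or has the form $\alpha z_1+\beta z_2$. At a junction it has the form
\[
\gamma y_i+\alpha z_1+\beta z_2\qquad\text{or}\qquad y_i(\alpha z_1+\beta z_2)+\gamma z_1z_2,
\]
with $\alpha,\beta,\gamma>0$. All of these are stable.

Now take $\prod_vP_v$. For each side $f=vv'$, apply $\partial_{z_{v,f}}+\partial_{z_{v',f}}$ and then set both variables to $0$. If $f$ separates an attached face from its cell, use only the derivative corresponding to the prescribed orientation. The result is the sum over all arrow configurations, and it is a stable polynomial in $y_1,\dots,y_4$.

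The increments around the boundary sum to zero, so this polynomial has the form $\sum_{i<j}Z_{ij}y_iy_j$. Its six coefficients are partition functions. The products $Z_{ij}Z_{kl}$ over complementary pairs are
\[
a_1^2=Z(\cP)Z(\cP^{A_1\cup A_3}),\qquad a_2^2=Z(\cP^{A_1})Z(\cP^{A_3}),\qquad a_3^2=Z(\cP^{A_1\cup A_2\cup A_3})Z(\cP^{A_1\cup A_3\cup A_4}).
\]
The symmetric matrix $(Z_{ij})$, with zero diagonal, has one positive eigenvalue. Its determinant
\[
-(a_1+a_2+a_3)(a_2+a_3-a_1)(a_1+a_3-a_2)(a_1+a_2-a_3)
\]
is therefore nonpositive, which forces $a_1\le a_2+a_3$. Raising all four arcs does not change $Z$, so this is the claim.
\end{proof}

\subsection{The overlap inequality}

\begin{proposition}\label{prop:overlap}
Let $A,B$ be disjoint arcs such that $\cP,\cP^A,\cP^B,\cP^{A\cup B}$ are admissible and bounded by $K$. Let $u,u^A,u^B$ be the means under the first three. Then $q=q(\cP;A,B)\le1$. For $d(x)\ge10$ and $Q=\Lambda_{d(x)/2}(x)$,
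\[
\frac1{|Q|}\sum_{y\in Q}\big(u^A(y)-u(y)\big)\big(u^B(y)-u(y)\big)\le C(K)\,\frac{\sqrt{1-q}}q .
\]
\end{proposition}

\begin{proof}
Let $w_{00},w_{10},w_{01},w_{11}$ be the weights of the four models, as functions of the free heights. By \eqref{eq:lattice}, $w_{10}(h)w_{01}(h')\le w_{00}(h\wedge h')w_{11}(h\vee h')$.

Fix functions $f_-\le f_+$. For $X\subset\{f_-\ne f_+\}$, let $f_X$ equal $f_+$ on $X$ and $f_-$ elsewhere, and let $X^c$ be the complement of $X$ in $\{f_-\ne f_+\}$. Using the previous inequality twice,
\begin{multline*}
\big[w_{10}(f_X)w_{01}(f_{X^c})\big]\big[w_{01}(f_Y)w_{10}(f_{Y^c})\big]\\
\le\big[w_{11}(f_{X\cup Y})w_{00}(f_{(X\cup Y)^c})\big]\big[w_{00}(f_{X\cap Y})w_{11}(f_{(X\cap Y)^c})\big].
\end{multline*}
The two brackets on each side have the same sum over their index. The four functions theorem \cite{AD} thus gives
\[
\sum_Xw_{10}(f_X)w_{01}(f_{X^c})\le\sum_Xw_{00}(f_X)w_{11}(f_{X^c}).
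\]
Let $\nu$ be the law of $(h\wedge h',h\vee h')$ for independent samples from $\cP$ and $\cP^{A\cup B}$. Let $\nu'$ be the same law for $\cP^A$ and $\cP^B$. We have shown that $q\nu'\le\nu$, and in particular $q\le1$.

The \emph{overlap}
\[
V=\frac1{|Q|}\sum_{y\in Q}\big(h(y)-u(y)\big)\big(h'(y)-u(y)\big)
\]
is a function of $(h\wedge h',h\vee h')$. By independence, $\nu[V]=0$, and $\nu'[V]$ is the left-hand side of the claim. By independence and \eqref{eq:corr},
\[
\nu[V^2]\le\frac{C(K)}{|Q|^2}\sum_{y,y'\in Q}\log^4\Big(2+\frac{d(x)}{1+|y-y'|}\Big)\le C(K).
\]
The positive measure $\nu-q\nu'$ has mass $1-q$ and is at most $\nu$. Hence
\[
q\,\nu'[V]=-(\nu-q\nu')[V]\le\sqrt{(1-q)\,\nu[V^2]}.\qedhere
\]
\end{proof}

\section{Proof of boundary mixing (Theorem~\ref{thm:mixing})}\label{sec:mixing}

\subsection{Setting of the proof}

Fix simply connected domains $\Omega_n$, faces $o_n$ with $d(o_n)\to\infty$, and boundary conditions $\zeta_n$ bounded by $K$. By truncating an extension of $\zeta_n$ between $\pi_{-K-1}$ and $\pi_K$, we obtain an extension $h_n$ with $|h_n|\le K+1$.

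Let $\varphi_n:\widehat\Omega_n\to\D$ be conformal with $\varphi_n(o_n)=0$. By the Beurling estimate and Koebe's theorem (see \cite[Chapter~3]{Law}), every curve $\gamma$ in $\widehat\Omega_n$ satisfies
\begin{equation}\label{eq:beurling}
\operatorname{diam}\varphi_n(\gamma)\le C\sqrt{\operatorname{diam}(\gamma)/d(o_n)} .
\end{equation}
Thus each site has a \emph{position} in $\overline\D$, defined up to $o(1)$. Sites at bounded graph distance have positions at distance $o(1)$. Rescale by $d(o_n)$ around $o_n$ and pass to a subsequence along which $\varphi_n^{-1}$ converges to a conformal map onto a domain $\cD$. By Lemma~\ref{lem:harm}, for bounded decorated boundary conditions the means converge along subsequences. We regard the limits as bounded harmonic functions on $\D$. Write $\hm(A)$ for the harmonic measure of $A\subset\partial\D$, as a function on $\D$.

\begin{lemma}\label{lem:radial}
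Suppose that all prescribed heights with positions near an open arc $J$ are at most $k\in\Z$. Then any limit of the means has radial limits at most $k$ almost everywhere on $J$.
\end{lemma}

\begin{proof}
Run a Brownian motion in $\cD$. Its distance to $\partial\cD$ tends to $0$ as it exits. Suppose that its image in $\D$ exits through $J$. By \eqref{eq:beurling}, for any $L$, the hypothesis of Lemma~\ref{lem:localmax} holds at the points it visits just before exiting, when $n$ is large. So the limiting mean tends to a value at most $k$ along the path. This value is almost surely the radial limit at the exit point.
\end{proof}

\subsection{Junctions}

Raising an arbitrary arc need not preserve admissibility, so we choose the junctions with care.

\begin{lemma}\label{lem:junction}
For every half-circle $J$ there are arcs $X_n$ converging to $J$ such that $\zeta_n+2\cdot\one_{X_n}$ is admissible.
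\end{lemma}

\begin{proof}
Work in the planar graph of non-corner sites. Let $S$ be the set of sites that can be reached, along a path on which $h_n$ decreases, from a site positioned in the half-disc of $J$. These paths have bounded length. Hence, apart from cells with positions tending to the ends of $J$, the cells of $J$ lie in one component $S'$ of $S$, and the other cells lie in one component $T$ of the complement of $S'$.

Both $T$ and its complement $X$ are connected, so by planarity the cells of $X$ form an arc. An edge from $X$ to $T$ leaves $S$, so $h_n$ increases along it. Therefore $h_n+2\cdot\one_X$ is a height function on non-corner sites.
\end{proof}

Fix distinct points $p_1,p_2,\ldots\in\partial\D$ such that those with even index are dense, and so are those with odd index. Apply Lemma~\ref{lem:junction} to the half-circle that starts (for even $j$) or ends (for odd $j$) at $p_j$. This gives a junction near $p_j$ at which a counterclockwise jump of $2(-1)^j$ may be added.

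Let $\cG_N$ be the set of step functions $g:\partial\D\to2\Z$ whose only possible jumps are $2(-1)^j$ at $p_j$, for $j\le N$. Let $\cG=\bigcup_N\cG_N$. We identify $g$ with the function on cells that jumps at the corresponding junctions. An attached face gets the value of its cell. An arc $A$ is \emph{raisable for $g$} if $g+2\cdot\one_A\in\cG$.

\subsection{Interpolation by half steps}

Fix $N$, and set $k_0=-K-2$. The \emph{gaps} are the sites positioned within $N^{-2}$ of one of $p_1,\dots,p_N$. Let $\kappa$ be the smallest height function that is at least $\pi_{k_0}$ everywhere and at least $h_n$ on the gaps. Then $\kappa\le h_n$, with equality on the gaps, and $\kappa=\pi_{k_0}$ beyond a bounded distance from the gaps.

Let $e_k=((-1)^k,0)$. For $k_0\le k\le K$, define a decorated boundary condition $\cP_k$ as follows.
\begin{itemize}
\item The cells have heights $\zeta_k=\operatorname{median}(\kappa,\pi_k,h_n)$.
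\item If $x$ is a cell with $\kappa(x)\le k<h_n(x)$, and the site adjacent to $x$ in the direction $e_k$ is a face of $\Omega_n$, then this face is attached to $x$, with height given by $\pi_k$.
\end{itemize}
Thus $\cP_K$ is the original boundary condition, while $\cP_{k_0}$ takes values in $\{k_0,k_0+1\}$ away from the gaps. On the cells in the gaps, $\cP_k$ equals $\zeta_n$ and has no attached faces.

\begin{lemma}[Half steps]\label{lem:half}
Let $g\in\cG_N$ and let $n$ be large. Then $\cP_k+g$ is admissible. For faces $x$ with $d(x)>3$, its mean $u_k$ satisfies
\[
u_k(x)\le u_{k+1}(x)\le u_k(x-e_{k+1})+1 .
\]
\end{lemma}

\begin{proof}
The height function $\operatorname{median}(\kappa,\pi_k,h_n)$ extends $\cP_k$. Indeed, on an attached face we have $\kappa\le k+1$ and $h_n\ge k$, so $\kappa\le\pi_k\le h_n$ by parity. To extend $\cP_k+g$, it is enough to check that it is $1$-Lipschitz for the graph distance on non-corner sites. Only pairs at bounded distance matter. If $g$ agrees on such a pair, there is nothing more to check. Otherwise both sites lie deep in a gap, on either side of one junction, and Lemma~\ref{lem:junction} applies.

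Let $h$ and $h'$ be any configurations for $\cP_k+g$ and $\cP_{k+1}+g$. The two decorated boundary conditions differ only at places where $g$ is locally constant, and we take $g=0$ there. At a junction, replace the value of a corner that has no effect on the measure by the average of its neighbours. Then $h$ and $h'$ are $1$-Lipschitz on all sites.

\smallskip\noindent\emph{First inequality.}
By Holley's inequality, it suffices to show that $h\le h'$ on every site prescribed in either model. This is clear on cells. If a face is attached to $x$ in $\cP_k$, then $\zeta_{k+1}(x)\ge k+1$. On that face $h'\ge k$, and so $h'\ge\pi_k=h$ by parity. If a face is attached to $x$ in $\cP_{k+1}$, then $\zeta_k(x)\le k+1$. On that face $h\le k+2$, and so $h\le\pi_{k+1}=h'$.

\smallskip\noindent\emph{Second inequality.}
Write $e=e_{k+1}=-e_k$. Let $W$ be the set of faces $z$ such that $z$ is free in $\cP_{k+1}$ and $z-e$ is free in $\cP_k$. We compare $h'$ with $h(\cdot-e)+1$ on $W$, given the heights elsewhere. Each cell of $W$ lies in a site $x$ of $\Omega_n$, and its translate by $-e$ lies in an adjacent site $y$. By Holley's inequality, it suffices to show that
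\begin{equation}\label{eq:halfstep}
h'(x)\le h(y)+1 .
\end{equation}
At least one of $x$ and $y$ is a cell of $\Omega_n$. Otherwise $x$ would not be attached in $\cP_{k+1}$, nor $y$ in $\cP_k$, and $x$ would belong to $W$. If $x$ or $y$ is a cell on which $\zeta_k=\zeta_{k+1}$, then \eqref{eq:halfstep} follows from the Lipschitz property. Three cases remain.
\begin{itemize}
\item Both are cells. Then \eqref{eq:halfstep} holds because $\kappa(x)\le\kappa(y)+1$, $h_n(x)\le h_n(y)+1$ and $\pi_{k+1}(x)=\pi_k(y)+1$.
\item Only $y$ is a cell. Then $\zeta_k(y)=k$ and $\zeta_{k+1}(y)=k+2$. So $x$ is attached to $y$ in $\cP_{k+1}$, and $h'(x)=k+1=h(y)+1$.
\item Only $x$ is a cell. Then $\zeta_k(x)=k$ and $\zeta_{k+1}(x)=k+2$. So $y$ is attached to $x$ in $\cP_k$, and $h(y)=k+1=h'(x)-1$.\qedhere
\end{itemize}
\end{proof}

\subsection{From half influence to full influence}

Let first $n\to\infty$ and then $N\to\infty$, along subsequences for which all the means and all the ratios $q$ converge. There are countably many of these quantities. Let $u_k[g]$ be the limit of the means under $\cP_k+g$, and write $q_k(g;A,B)$ for the limiting ratios. For $A$ raisable for $g$, define the influence
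\[
v_k(g;A)=u_k[g+2\cdot\one_A]-u_k[g].
\]
It is harmonic, with values in $[0,2]$ by monotonicity.

\begin{lemma}[Self-improvement]\label{lem:improve}
Fix $k$. Suppose that $v_k(g;A)\ge2\hm(A)-1$ for all $g\in\cG$ and all raisable $A$. Then $v_k(g;A)=2\hm(A)$ for all of them.
\end{lemma}

\begin{proof}
We drop the index $k$. Each influence is nonnegative, with radial limits at least $1$ almost everywhere on its arc. Hence
\begin{equation}\label{eq:halfinf}
v(g;A)\ge\hm(A).
\end{equation}
Fix $g$, a raisable arc $A_1$, and a point $p\notin\overline{A_1}$ that is not one of the $p_j$. Set $w_i=(1-2^{-i})p$. For large $s$, choose a raisable arc $A_3\ni p$ whose ends are at distances comparable to $2^{-s}$ from $p$. Let $A_2$ and $A_4$ be the two remaining arcs, and set $g'=g+2\cdot\one_{A_1\cup A_3}$.

Subdivide $A_2$ and $A_4$ at points $p_j$ of odd index at which $g$ does not jump. Do this so that, for each $i$ with $i_0\le i\le s-i_0$, there are pieces $B_i\subset A_2$ and $B_i'\subset A_4$ whose lengths and distances to $p$ are comparable to $2^{-i}$. The pieces for different $i$ are distinct, and $i_0$ does not depend on $s$.

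Starting from $g'$, raise the pieces of each of the two arcs one at a time, counterclockwise. All functions obtained in this way belong to $\cG$ and lie between $g$ and $g+2$. The ratio $q(g';A_2,A_4)$ telescopes into a product of ratios, one for each pair of pieces. Each factor is at most $1$ by Proposition~\ref{prop:overlap}.

Consider the factor of $(B_i,B'_i)$, and apply Proposition~\ref{prop:overlap} at the face with position $w_i$. By Koebe's theorem, the image of $Q$ stays at bounded hyperbolic distance from $w_i$. By \eqref{eq:halfinf}, the influences of $B_i$ and $B_i'$ are bounded below on it. This factor is therefore at most $1-c$, where $c>0$ depends on neither $i$ nor $s$. Hence
\[
q(g';A_2,A_4)\le(1-c)^{s-2i_0}\longrightarrow0\qquad(s\to\infty).
\]
Proposition~\ref{prop:triangle} now gives $q(g;A_1,A_3)\to1$.

Apply Proposition~\ref{prop:overlap} to $A_1$ and $A_3$ at $w_s$. The influence of $A_3$ is bounded below there by \eqref{eq:halfinf}. So the average of $v(g;A_1)$ over the box tends to $0$, and $v(g;A_1)(w_s)\to0$ by Harnack's inequality.

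Thus $v(g;A_1)$ has radial limit $0$ almost everywhere outside $A_1$, and $v(g;A_1)\le2\hm(A_1)$. The complementary arc is raisable for $g+2\cdot\one_{A_1}$, and its influence is $2-v(g;A_1)$. The same bound for this arc gives the reverse inequality.
\end{proof}

\begin{proposition}\label{prop:full}
For all $k_0\le k\le K$, all $g\in\cG$ and all raisable $A$, we have $v_k(g;A)=2\hm(A)$.
\end{proposition}

\begin{proof}
Away from the gaps, $\cP_{k_0}+g$ lies between $k_0+g$ and $k_0+1+g$. The gaps have total length $O(1/N)$. By Lemma~\ref{lem:radial} and its symmetric version,
\[
k_0+H_g\le u_{k_0}[g]\le k_0+1+H_g .
\]
So the hypothesis of Lemma~\ref{lem:improve} holds for $k_0$.

By Lemma~\ref{lem:half}, $u_k[g]\le u_{k+1}[g]\le u_k[g]+1$ for every $g$. Therefore $v_{k+1}(g;A)\ge v_k(g;A)-1$. The conclusion of Lemma~\ref{lem:improve} for $k$ thus implies its hypothesis for $k+1$.
\end{proof}

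\begin{proof}[Proof of Theorem~\ref{thm:mixing}]
By Lemma~\ref{lem:push}, we may assume $\Omega=\Omega'=U$, with boundary conditions bounded by $K+1$ that agree outside $A$. Suppose that the theorem fails along a sequence with $d(x_n)\to\infty$. By symmetry, we may assume that $u^{\zeta'_n}(x_n)-u^{\zeta_n}(x_n)$ exceeds the stated bound. Use the construction above with $o_n=x_n$ and with $K+1$ in place of $K$. Its top level is $\zeta_n$, whatever $N$ is.

Along a subsequence, the sets $A_n$ converge to a finite union $A_\infty$ of closed arcs and points, and $\hm_{U_n}(x_n,A_n)\to\hm(A_\infty)(0)$. By raising nested arcs, starting from $0$, we obtain $g\in\cG$ such that $g\ge0$, $g=2K+2$ near $A_\infty$, and
\[
H_g(0)\le(2K+2)\hm(A_\infty)(0)+\eps/2 .
\]
(If $A_\infty$ is the whole circle, take $g$ constant.) For large $n$, $\zeta'_n\le\zeta_n+g$. By monotonicity and Proposition~\ref{prop:full}, along a subsequence,
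\[
\limsup_n\big(u^{\zeta'_n}(x_n)-u^{\zeta_n}(x_n)\big)\le H_g(0).
\]
This is a contradiction.
\end{proof}

\section{Proof of GFF convergence (Theorem~\ref{thm:main})}\label{sec:gff}

We return to macroscopic units. Let $K$ bound the $\zeta_\delta$, and set $\bar h=h_\delta-u_\delta$ and
\[
\Psi^\delta_n(x_1,\dots,x_n)=\E[\bar h(x_1)\cdots\bar h(x_n)].
\]
Condition (2) gives $d_\infty(x)\le|x|+C$. When a point $x_j$ is fixed, we may replace $\bar h(x_j)$ by its conditional mean given the outside of a small box around $x_j$. By \eqref{eq:cond}, this variable is bounded in every $L^p$. We write $X$ for the product of these variables over the fixed points.

\subsection{Tightness of the correlation functions}

By Lemma~\ref{lem:harm} and H\"older's inequality, replacing $\bar h(x_i)$ by its average over a small circle changes $\Psi_n^\delta$ by $o(1)$, locally uniformly on distinct points. Average over the radius, in each variable in turn. Together with \eqref{eq:corr}, this shows that the $\Psi_n^\delta$ are precompact and that their limits are harmonic in each variable. The same holds for $u_\delta$. We fix a subsequence along which $\Psi^\delta_n\to\Psi_n$ for all $n$. Note that $\Psi_1=0$, and set $\Psi_0=1$.

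\subsection{Correlation functions near the boundary}

\begin{lemma}\label{lem:bdry}
For fixed $x_2,\dots,x_n$, $\Psi_n\to0$ as $x_1$ tends to a point $z\in\partial\cD$.
\end{lemma}

\begin{proof}
Fix $R$ much smaller than $\rho$ and than the distances from $z$ to the $x_j$, $j\ge2$. Let $r=|x_1-z|\ll R$, and let $U_0=\Omega_\delta(x_1,R/2)$. It touches exactly one component $F$ of the complement of $\Omega_\delta$.

Let $W$ be the union of those $*$-components of $\Omega_\delta\setminus U_0$ that contain some $x_j$ or touch a component of the complement other than $F$. There are at most $m+n$ of them. Set $U=\Omega_\delta\setminus W$. Since $F$ is connected and larger than the box, $U$ is simply connected. For the same reason, the cells of $U$ lying in $W$ form a set $A$ consisting of a number of arcs bounded in terms of $m+n$. These cells lie outside $\Lambda_{R/2}(x_1)$. By the Beurling estimate, $\hm_U(x_1,A)\le C\sqrt{r/R}$ for small $\delta$.

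Run the $t$-exploration at scale $R$ around $x_1$, with $t\ge K$, revealing only faces of $W$. It determines $X$. If it succeeds, Theorem~\ref{thm:mixing} compares the conditional law with the original one. The conditional mean of $\bar h(x_1)$ is then at most $Ct\sqrt{r/R}+o(1)$ in absolute value, as $\delta\to0$. By Lemma~\ref{lem:apriori}, the exploration fails with probability at most $Ce^{-t/C}$, and the conditional mean is bounded in $L^4$ uniformly in $r$. Therefore
\[
|\Psi_n(x_1,\dots,x_n)|\le Ct\sqrt{r/R}+Ce^{-t/C}.
\]
Let $r\to0$ and then $t\to\infty$.
\end{proof}

\subsection{Correlation functions when merging points}

\begin{lemma}\label{lem:merge}
Fix $x_2,\dots,x_n$ and set $\lambda=\log(1/|x_1-x_2|)$. As $x_1\to x_2$,
\[
\Psi_n(x_1,\dots,x_n)=\frac{\sigma^2}{2\pi}\,\lambda\,\Psi_{n-2}(x_3,\dots,x_n)+O(\lambda^{3/4}).
\]
\end{lemma}

\begin{proof}
For $i=1,2$, let $f_i$ be a fixed smooth radial probability density, rescaled to the disc of radius $|x_1-x_2|/4$ around $x_i$. Write $\bar h(f_i)$ for the integral of $\bar h$ against $f_i$. By harmonicity, $\Psi_n=\lim\E[\bar h(f_1)\bar h(f_2)X]$.

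Run the $t$-exploration at a small fixed scale $R$ around $x_2$, with $t=\lceil\lambda^{1/4}\rceil$. It determines $X$. By \eqref{eq:corr}, $\|\bar h(f_i)\|_p\le C_p\lambda$, so failure contributes $O(\lambda^2e^{-t/C})=o(1)$.

On success, choose an unrevealed even domain containing $\Lambda_{R/2}(x_2)$ whose boundary is within distance $10\delta$ of the revealed faces. Given the heights outside it, its boundary condition is bounded by $t+O(1)$. By \eqref{eq:coupling}, we may couple $h$ with the zero-boundary model $h^0$ in that domain so that $|\bar h-h^0|\le Ct$.

These even domains contain $\Lambda_{R/2}(x_2)$ and lie in $\Lambda_{2R}(x_2)$, so they form a precompact family for Carath\'eodory convergence. By Theorem~\ref{thm:inputs}(e) and \eqref{eq:corr}, for small $\delta$ and uniformly over this family,
\[
\E[h^0(f_i)h^0(f_j)]=\frac{\sigma^2}{2\pi}\lambda+O(1),\qquad i,j\in\{1,2\}.
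\]
The conditional mean of $\bar h(f_1)\bar h(f_2)$ is thus $\frac{\sigma^2}{2\pi}\lambda+O(t\sqrt\lambda+t^2)$. Multiply by $X$ and take expectations.
\end{proof}

\subsection{Identification of the limit}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix distinct points $x_2,\dots,x_n$ and consider
\[
x_1\longmapsto\Psi_n(x_1,\dots,x_n)-\sigma^2\sum_{j=2}^nG_\cD(x_1,x_j)\,\Psi_{n-2}\big((x_i)_{i\ne1,j}\big).
\]
This function is harmonic away from the $x_j$. By Lemma~\ref{lem:merge}, it is $o(\log(1/|x_1-x_j|))$ near $x_j$, so these singularities are removable. It tends to $0$ on $\partial\cD$ by Lemma~\ref{lem:bdry}. If $\cD$ is unbounded, it is bounded at infinity by \eqref{eq:corr}. By the maximum principle, it vanishes.

This is the recursion for Wick's formula, and it identifies every subsequential limit. The bound \eqref{eq:corr} is locally integrable. By dominated convergence, all joint moments of the integrals of $\bar h$ against test functions converge to those of $\sigma\Gamma^\cD$. Convergence in law follows.
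\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:explicit}]
It remains to show that any limit of $u_\delta\circ\varphi_\delta^{-1}$ has radial limit $b$ almost everywhere. Near a point of the first kind, this is Lemma~\ref{lem:radial} applied to $h$ and to $-h$.

Near a point $p$ of the second kind, let $e$ be a lattice step along the segment. The map $h\mapsto2b(p)-h(\cdot-e)$ preserves the model and the boundary condition on the segment. Fix $L$, and let $x$ be close to the boundary with position near $p$. By \eqref{eq:beurling}, $\Omega_\delta(x,2Ld(x))$ is a rectangle standing on the segment. Apply Theorem~\ref{thm:mixing} with $U=\Omega_\delta(x,Ld(x))$ to the model and its image under this map. We obtain
\[
|u_\delta(x)+u_\delta(x-e)-2b(p)|\le C/L+o(1).
\]
Since $L$ is arbitrary, the Brownian argument of Lemma~\ref{lem:radial} shows that the radial limit is $b(p)$ almost everywhere near $p$.
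\end{proof}

\end{document}
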